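# Reducibility and KAM for derivative wave equations and half-wave equations in any dimension, up to the sharp order

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a flat torus of any dimension, we prove that linear wave and half-wave equations with a small quasi-periodic Hamiltonian perturbation are reducible for most frequencies, whenever the perturbation has lower order than the principal part. For the corresponding forced equations with derivatives in the nonlinearity, we construct smooth, linearly stable quasi-periodic solutions. The restriction on the order is sharp for reducibility: in dimension at least two, arbitrarily small perturbations of principal order can produce unbounded solutions for almost every frequency.

**Keywords.** Reducibility, KAM, derivative wave equation, unbounded perturbation.

**Mathematics Subject Classification:** 37K55, 35L05, 35B15.

## 1. Introduction and Main Results

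A linear system with quasi-periodic coefficients is reducible if a quasi-periodic change of variables makes it autonomous. For a PDE, reducibility controls Sobolev norms for all time, and it is the usual route to the linear stability of quasi-periodic solutions.

In one space dimension, KAM methods can handle unbounded perturbations [BG, BBM]. Berti, Biasco and Procesi [BBP] proved a KAM theorem for the Hamiltonian derivative wave equation. Lou [L] studied the reducibility of linear derivative wave and half-wave equations on an interval under Brjuno–Rüssmann conditions. Sun and Li [SL] allowed perturbations of order $1/2$ of the relativistic Schrödinger equation. Berti, Feola, Procesi and Terracina [BFPT] reached the principal order for Klein–Gordon equations on the circle, under symmetry assumptions.

In higher dimension, reducibility is known for Schrödinger equations on the square torus [EK] and on Zoll manifolds [FGN], where the eigenvalues form separated clusters. For the wave equation on a torus the differences of the frequencies are dense. Montalto [M] treated Kirchhoff-type and finite rank perturbations. Bourgain [B] and Berti and Bolle [BB] constructed quasi-periodic solutions of semilinear wave equations without proving reducibility. With derivatives in the nonlinearity, there are results on periodic solutions [XYY] and on traveling waves of translation invariant equations [FMT, YY].

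Let $\mathbb T^d_\Gamma=\mathbb R^d/\Gamma$ be any flat torus, with dual lattice $\Gamma^*$. Let $D_m=\sqrt{-\Delta+m}$, and fix $m>0$. We consider the equations of [L] on $\mathbb T^d_\Gamma$,
$$\partial_{tt}u-\Delta u+mu+\epsilon V(\omega t)D_mu=0,\tag{1.1}$$
$$\mathrm i\partial_tu+D_0u+\epsilon V(\omega t)u=0,\tag{1.2}$$
with $\omega\in[0,2\pi]^n$, and we allow $V$ to be unbounded.

*Assumption 1.* For $\theta\in\mathbb T^n$, the operator $V(\theta)u=\sum_{\xi\in\Gamma^*}v(\theta,x,\xi)\hat u(\xi)e^{\mathrm i\xi\cdot x}$ is symmetric and has order $\beta$:
$$|\partial_{\theta,x}^{\alpha}\partial_\xi^{\alpha'}v|\le C_{\alpha\alpha'}\langle\xi\rangle^{\beta-|\alpha'|}\quad\text{for all }\alpha,\alpha'.$$

A real function $V(\theta,x)$, as in [L], has $\beta=0$. Conjugation by $D_m^{1/2}$ shows that (1.1) covers every symmetric pseudodifferential perturbation of $-\Delta+m$ of order $\beta+1$. Thus a scalar potential, the case posed in [M], corresponds to $\beta=-1$, a magnetic potential to $\beta=0$, and a change of metric to $\beta=1$. Our subject is the range $0\le\beta\le1$, where the perturbation does not decay at high frequency.

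**Theorem 1.1.** *Let $n,d\ge1$ and let Assumption 1 hold with $\beta<1$. There are Borel sets $\mathcal O_\epsilon\subset[0,2\pi]^n$, with $\operatorname{mes}([0,2\pi]^n\setminus\mathcal O_\epsilon)\to0$ as $\epsilon\to0$, such that (1.1) and (1.2) are reducible for $\omega\in\mathcal O_\epsilon$.*

*More precisely, put $W=(D_mu+\mathrm iu_t,\,D_mu-\mathrm iu_t)$ for (1.1) and $W=u$ for (1.2). Then*
$$W(t)=\Psi(\omega t)e^{-\mathrm itA}\Psi(0)^{-1}W(0),\tag{1.3}$$
*where $A$ is self-adjoint with discrete spectrum. The maps $\Psi(\theta)^{\pm1}$ are symplectic, are bounded on every $H^s$ uniformly in $\theta$, and preserve smooth functions of $(\theta,x)$. The measure estimate depends on $V$ only through finitely many $C_{\alpha\alpha'}$.*

**Corollary 1.1.** *For $\omega\in\mathcal O_\epsilon$ and $s\in\mathbb R$, every solution with $W(0)\in H^s$ is almost periodic in $H^s$, and*
$$C^{-1}\|W(0)\|_s\le\|W(t)\|_s\le C\|W(0)\|_s\qquad(t\in\mathbb R),$$
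*with $C$ independent of the solution.*

Next we consider the forced nonlinear equations
$$\partial_{tt}u-\Delta u+mu+\epsilon D_m^{\beta_1}f(\omega t,x,D_m^{\beta_2}u)=0,\qquad\beta_1+\beta_2<2,\tag{1.4}$$
$$\mathrm i\partial_tw=D_mw+\epsilon D_m^{\beta/2}(\partial_{\bar w}F)(\omega t,x,D_m^{\beta/2}w),\qquad\beta<1.\tag{1.5}$$
Here $f$ and $F$ are arbitrary smooth real functions on $\mathbb T^n\times\mathbb T^d_\Gamma\times\mathbb R$ and $\mathbb T^n\times\mathbb T^d_\Gamma\times\mathbb C$. The nonlinearity of [BBP] has $(\beta_1,\beta_2)=(0,1)$.

**Theorem 1.2.** *Let $n,d\ge1$. For $\omega\in[0,2\pi]^n$ outside a set whose measure tends to $0$ with $\epsilon$, equations (1.4) and (1.5) have $C^\infty$ quasi-periodic solutions with frequency $\omega$, which tend to $0$ uniformly as $\epsilon\to0$. These solutions are linearly stable: the linearized equation, in the complex form of Section 5.3, satisfies (1.3) and the conclusion of Corollary 1.1.*

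Theorem 1.1 fails for $\beta=1$, in contrast with the one-dimensional result [BFPT].

**Theorem 1.3.** *Let $d\ge2$ and $\Gamma=(2\pi\mathbb Z)^d$. For each of (1.1) and (1.2) there are real functions $a(\theta_1,x)$, arbitrarily small in $C^\infty$, with the following property. If $\epsilon V=\frac12(aD_m+D_ma)$, then for every irrational $\omega_1\in(0,2\pi)$ and every $s>0$, some solution with $W(0)\in H^s$ has $\sup_{t\ge0}\|W(t)\|_s=\infty$.*

The proof of Theorem 1.1 has to overcome two obstacles.

First, the resonances $\omega\cdot\ell+j\cdot\xi/|\xi|\approx0$ occur for every $\omega$, and they strongly couple arbitrarily many modes. We isolate them by a quantum version of Nekhoroshev's construction [N]. This follows Parnovski and Sobolev [PS] and Bambusi, Langella and Montalto [BLM, BL]; the latter papers obtain $t^\varepsilon$ bounds for superlinear dispersion. In our setting the time harmonic $\ell$ is a linear function of the space harmonic $j$ on each resonant block. A rotation of the kind used in [MP, E] therefore makes the block autonomous.

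Second, the blocks depend discontinuously on $\omega$, and their eigenvalues can have large derivatives, so the usual measure estimates do not apply. We impose instead a condition on the *original* operator: nearly equal eigenvalues must have nearly equal gradients in $\omega$. A rank argument shows that this holds for most $\omega$. In a suitable gauge it implies all second Melnikov conditions. These lose derivatives, which a smoothing remainder compensates, as in [M, BBHM].

## 2. Functional setting

Until the end of Section 6 we assume $0\le\beta<1$, a negative order being treated as order $0$. Put
$$\delta=(1-\beta)/3,\qquad\rho=1-\delta.$$

Let $\mathcal H^s=H^s(\mathbb T^n\times\mathbb T^d_\Gamma;\mathbb C^2)$, with norm $\|\cdot\|_s$ and Fourier indices $z=(k,\xi)\in\mathcal Z=\mathbb Z^n\times\Gamma^*$. The subspace of $\theta$-independent functions is $H^s$. Its Fourier basis is $e_a$, where $a=(\xi,\sigma)\in\Gamma^*\times\{\pm\}$. We write $\Lambda=\langle D_x\rangle$, $D_\theta=-\mathrm i\partial_\theta$ and $J=\operatorname{diag}(1,-1)$.

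An operator $B$ is *$J$-symmetric* or *$J$-skew* if $JB$ is symmetric or skew-symmetric. It is *diagonal* if it commutes with $J$.

**Symbols.** Let $\zeta=(\ell,j)\in\mathcal Z$ and $\xi\in\mathbb R^d$. The class $\mathcal S^r$ consists of the $2\times2$ matrix functions $g(\zeta,\xi)$ such that
$$|g|_{r,q}=\max_{|\alpha|\le q}\sup\ \langle\zeta\rangle^q\langle\xi\rangle^{\rho|\alpha|-r}|\partial_\xi^\alpha g|<\infty\quad\text{for all }q.$$
We also use $\lceil g\rceil_s=\sup\langle\zeta\rangle^s\langle\xi\rangle^{-1}|g|$.

We identify $g$ with the operator whose matrix entry from $(k,\xi)$ to $(k+\ell,\xi+j)$ is $g(\zeta,\xi+j/2)$. This is a $\theta$-dependent operator in $x$. The operator of Assumption 1 has symbol $\hat v(\zeta,\xi-j/2)$, of class $\mathcal S^\beta$. By Schur's test, elements of $\mathcal S^1$ map $\mathcal H^1$ to $\mathcal H^0$.

The symbol of a product is
$$\sum_{\zeta'+\zeta''=\zeta}g_1(\zeta',\xi+j''/2)\,g_2(\zeta'',\xi-j'/2).$$
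Hence, by the mean value theorem,
$$\mathcal S^r\mathcal S^{r'}\subset\mathcal S^{r+r'},\qquad[\mathcal S^r,\mathcal S^{r'}]\subset\mathcal S^{r+r'-\rho}\ \text{ for diagonal operators}.\tag{2.1}$$
Each seminorm of the result is bounded by finitely many seminorms of the factors.

**Smoothing operators.** For $Q(\theta)=\sum_\ell\hat Q(\ell)e^{\mathrm i\ell\cdot\theta}$ and $s\ge0$, put
$$[Q]_s=\sum_\ell\Big(\langle\ell\rangle^s\|\hat Q(\ell)\|+\|\Lambda^s\hat Q(\ell)\|+\|\hat Q(\ell)\Lambda^s\|\Big),$$
where $\|\cdot\|$ is the operator norm on $H^0$. We call $Q$ *smoothing* if all $[Q]_s$ are finite. This norm controls $Q$ on $\mathcal H^{\pm s}$ and $Q(\theta)$ on $H^{\pm s}$. It is bounded by a seminorm of $\mathcal S^{-s}$, and
$$[QQ']_s\le C_s([Q]_s[Q']_0+[Q]_0[Q']_s),\qquad[Q^i]_s\le i^{s+1}[Q]_0^{i-1}[Q]_s.\tag{2.2}$$

**Definition 2.1.** A family $U(\theta)$ is *admissible* if $U^{-1}=JU^*J$ and, for every real $s$, $U$ is bounded on $\mathcal H^s$ and $U(\theta)$ is bounded on $H^s$ uniformly in $\theta$.

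**Lemma 2.1.**

*(i) For each $s$ there is $s'=s'(s,n,d)$ such that $[U^{-1}QU]_s\le C[Q]_{s'}$ for admissible $U$. The constant depends only on the bounds for $U$.*

*(ii) Let $X$ be $J$-skew, with symbol supported in $|\zeta|\le\langle\xi\rangle/2$. Suppose that $X\in\mathcal S^r$, where either $r=0$, or $r=1$ and $X$ is diagonal. Then $e^{tX}$, $|t|\le1$, is admissible. Its bounds depend only on $s$ and on the single seminorm $|X|_{r,n+d+2}$.*

*Proof.* (i) The norms $[Q]_s$ and the norms of $Q:H^{-s}\to\mathcal H^s$ form equivalent families, since both express polynomial decay of the matrix entries in all indices. The second family is stable under multiplication by $U^{\pm1}$ on the left. For the right, use $[Q^*]_s=[Q]_s$.

(ii) Let $w$ be the weight $\langle z\rangle$ or $\langle\xi\rangle$. On the support of $X$,
$$|w(z+\zeta)^sw(z)^{-s}-1|\le C_s|\zeta|/\langle\xi\rangle.$$
By Schur's test, $w^sXw^{-s}-X$ has $L^2$ norm at most $C_s|X|_{r,n+d+2}$. Since $X$ is bounded or skew-symmetric, the energy estimate gives the flow and its bounds. ∎

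**Parameters.** A *jet* on $\mathcal O\subset\mathbb R^n$ is a pair $(w,\dot w)$ of Banach space valued functions, with $\dot w=(\dot w_1,\dots,\dot w_n)$. Its norm is the supremum, over $\omega\ne\omega'$ in $\mathcal O$, of
$$\|w(\omega)\|,\quad\|\dot w(\omega)\|,\quad\frac{\|\dot w(\omega')-\dot w(\omega)\|}{|\omega'-\omega|},\quad\frac{\|w(\omega')-w(\omega)-\dot w(\omega)\cdot(\omega'-\omega)\|}{|\omega'-\omega|^2}.$$
This is the Whitney $C^{1,1}$ norm. Jets of products and compositions are defined by the usual rules of differentiation.

## 3. Resonant Normal Forms

### 3.1 Definitions

Fix a smooth function $h$ on $\mathbb R^d$ with
$$h>0,\qquad|\partial^\alpha(h(\xi)-\langle\xi\rangle)|\le C_\alpha\langle\xi\rangle^{-|\alpha|}.\tag{3.1}$$
For symmetric $P\in\mathcal S^\beta$, the system
$$\mathrm i\partial_tW=J(h(D_x)+P(\omega t))W\tag{3.2}$$
has the $J$-symmetric Floquet operator
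$$K=K_0+JP,\qquad K_0=\omega\cdot D_\theta+Jh(D_x).$$
The $(\sigma,\sigma')$ entry of the symbol of $[K_0,X]$ is that of $X$ multiplied by
$$\Omega_{\sigma\sigma'}(\zeta,\xi)=\omega\cdot\ell+\sigma h(\xi+j/2)-\sigma'h(\xi-j/2).$$

**Definition 3.1.** Let $0<\gamma<1/2$ and $\tau_0=d(n+d)+1$. The set $\mathcal D_\gamma$ consists of the $\omega\in[0,2\pi]^n$ with the following two properties.

- **(D1)** $|\omega\cdot\ell|\ge\gamma|\ell|^{-n}$ for all $\ell\in\mathbb Z^n\setminus\{0\}$.
- **(D2)** Let $\zeta_i=(\ell_i,j_i)\in\mathcal Z$, $1\le i\le r$, have linearly independent $j_i$. Define $\varpi\in\operatorname{span}(j_i)$ by $\varpi\cdot j_i=-\omega\cdot\ell_i$. Then $\big||\varpi|-1\big|\ge\gamma(\max_i\langle\zeta_i\rangle)^{-\tau_0}$.

Since $\varpi$ is linear in $\omega$, integration along rays shows that $\{||\varpi|-1|<t\}$ has measure at most $C_nt$. Summing over the $\zeta_i$, and treating (D1) as usual, we get
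$$\operatorname{mes}([0,2\pi]^n\setminus\mathcal D_\gamma)\le C\gamma.\tag{3.3}$$
Condition (D2) plays the role of the polynomial Diophantine conditions of [B, BB].

A constant is called *uniform* if it depends only on $n,\Gamma,h,\beta,\gamma$ and the indices of the norms involved.

Let $\eta\in(0,1/4]$ be small and $R_0$ large. They will be fixed in Proposition 3.2 and Lemma 6.1. The *resonant set* of sign $\sigma$ is
$$\mathcal R_\sigma=\{(\zeta,\xi):\ |\xi|\ge R_0/2,\ \ |\zeta|\le\langle\xi\rangle^\eta,\ \ |\Omega_{\sigma\sigma}(\zeta,\xi)|\le\langle\xi\rangle^{-\delta}\}.$$

### 3.2 Reduction to normal form

**Proposition 3.1.** *For every $N$ there is $q=q(N,n,d,\beta,\eta)$ with the following property. If $|P|_{\beta,q}\le\epsilon_0\le1$, there is an admissible $U$ such that*
$$U^{-1}KU=K_0+Z+Q.$$
*Here $Z$ is symmetric and diagonal, $Z_{\sigma\sigma}$ is supported in $\mathcal R_\sigma$, $Q$ is smoothing, and*
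$$[Q]_N+\|Z\|_{\mathcal H^1\to\mathcal H^0}+\|U^{-1}D_\theta U-D_\theta\|_{\mathcal H^1\to\mathcal H^0}\le C\epsilon_0.$$
*For fixed $N,\eta,R_0$, the constant $C$ and all the bounds for $U$ are uniform.*

*Proof.* Fix an even cutoff $\chi$, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Set
$$\chi_0(\zeta,\xi)=\chi(|\zeta|\langle\xi\rangle^{-\eta})\,(1-\chi(|\xi|/R_0)).$$
Cutoffs and divisions below act entrywise on symbols. If $B\in\mathcal S^r$, then $(1-\chi_0)B$ lies in every $\mathcal S^{r'}$, because $\langle\xi\rangle\le C\langle\zeta\rangle^{1/\eta}$ on its support.

For $J$-symmetric $B\in\mathcal S^r$ we solve
$$[K_0,X]+\chi_0B=Z,\qquad X=(Z-\chi_0B)/\Omega,\tag{3.4}$$
in two ways.

(I) Let $Z$ be the diagonal part of $\chi_0B$. On the support of $\chi_0$ we have $|\Omega_{\sigma,-\sigma}|\ge c\langle\xi\rangle$, so $X\in\mathcal S^{r-1}$.

(II) For diagonal $B$, let $Z=\chi(\langle\xi\rangle^\delta\Omega)\chi_0B$. On the support of $\chi_0$ we have $|\partial_\xi^\alpha\Omega_{\sigma\sigma}|\le C\langle\zeta\rangle\langle\xi\rangle^{-|\alpha|}$. The functions $\chi(t)$ and $(1-\chi(t))/t$ are bounded with all their derivatives. Hence $Z\in\mathcal S^r$ and $X\in\mathcal S^{r+\delta}$, and both are diagonal.

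In both cases $X$ is $J$-skew. We now carry out the following construction twice. The first time we use (I) with $B_1=JP$. The second time we use (II), with $B_1$ the diagonal operator $Z$ produced the first time.

Write $\operatorname{ad}Y=[Y,X]$, with $X\sim\sum_{i\ge1}X_i$, and expand $\sum_l\operatorname{ad}^l(K_0+B_1)/l!$. Give $K_0$, $B_1$, $X_i$ the weights $0$, $1$, $i$. The terms of weight $i$ are $[K_0,X_i]+B_i$, where $B_i$ involves only $X_1,\dots,X_{i-1}$. Define $X_i,Z_i$ from $B_i$ by (3.4).

By induction, $B_i$ and $[K_0,X_i]$ lie in $\mathcal S^{\beta-(i-1)\delta}$. Indeed, by (2.1) a bracket with $X_i$ then lowers the order by at least $i\delta$, since $\beta-1\le-\delta$ in case (I) and $\beta+\delta-\rho=-\delta$ in case (II).

Fix $i_0$ large in terms of $N$. For $i>i_0$, multiply $X_i$ and $Z_i$ by $1-\chi(|\xi|/R_i)$; this operation commutes with $[K_0,\cdot]$. Let $R_i\to\infty$ so fast that the series for $X$, $[K_0,X]$ and $Z=\sum Z_i$ are asymptotic sums, as in Borel's lemma. We may also make their tails $i>i_0$ smaller than $\epsilon_0$ in any prescribed seminorm of the class of the $i_0$-th term. Only the $R_i$ depend on the higher seminorms of $P$.

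Taylor's formula gives
$$e^{-X}(K_0+B_1)e^X=\sum_{l<I}\frac{\operatorname{ad}^l(K_0+B_1)}{l!}+\int_0^1\frac{(1-t)^{I-1}}{(I-1)!}\,e^{-tX}\operatorname{ad}^I(K_0+B_1)\,e^{tX}\,dt.$$
By construction, the difference between the right side and $K_0+Z$ consists of elements of $\mathcal S^{\beta-(I-1)\delta}$ and their conjugates by $e^{tX}$. Since $I$ is arbitrary, Lemma 2.1 shows that this difference is smoothing. For $I=i_0$, the seminorms needed are $O(\epsilon_0)$ if $q$ is large, which gives the estimate of $Q$.

Let $U$ be the product of the two exponentials. The remainder of the first stage is transported through the second by Lemma 2.1(i). The bounds for $U$ come from Lemma 2.1(ii). Finally,
$$e^{-X}D_\theta e^X-D_\theta=\int_0^1e^{-tX}[D_\theta,X]e^{tX}\,dt,$$
and $[D_\theta,X]$ is $O(\epsilon_0)$ in $\mathcal S^1$. ∎

### 3.3 Resonant blocks

Fix $\sigma$. We join $\xi\in\Gamma^*$ to $\xi+j$ by a *link* with label $\zeta=(\ell,j)$ if $(\zeta,\xi+j/2)\in\mathcal R_\sigma$. The reverse link has label $-\zeta$. The connected components of this graph are called *blocks*.

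**Proposition 3.2.** *There is $\eta=\eta(n,d,\beta)$ such that the following holds for $\omega\in\mathcal D_\gamma$ and $R_0$ larger than a uniform constant. Each block $\mathcal B$ carries a function $k:\mathcal B\to\mathbb Z^n$ such that*
$$k(\xi+j)-k(\xi)=\ell\quad\text{for every link in }\mathcal B,\tag{3.5}$$
$$|\xi'-\xi|+|k(\xi')|\le CR_0^{-\delta/2}|\xi|\quad\text{for all }\xi,\xi'\in\mathcal B.\tag{3.6}$$
*The constant $C$ is absolute.*

*Proof.* Conditions (D1) and (D2) are even in $\omega$, so we may take $\sigma=+$. Points with $|\xi|<R_0/4$ have no links, and there we put $k=0$.

Let $R=|\xi_*|\ge R_0/4$. We work in the graph restricted to the shell $R/2\le|\xi|\le2R$. Put $\Theta=(4R)^\eta$ and $\hat\xi=\xi/|\xi|$. By (3.1), a link starting at a point $\xi$ of the shell satisfies
$$|\zeta|\le\Theta,\qquad|\omega\cdot\ell+\hat\xi\cdot j|\le\alpha_0:=2R^{-\delta}.$$
Define
$$\mathcal M(\xi,\alpha)=\operatorname{span}_{\mathbb R}\{\zeta\in\mathcal Z:\ |\zeta|\le\Theta,\ |\omega\cdot\ell+\hat\xi\cdot j|\le\alpha\}.$$

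*Step 1.* We show that there is $a_0=a_0(n,d)\ge1$ such that, for $\alpha\le\Theta^{-a_0}$ and $R$ large:

(a) $\mathcal M(\xi,\alpha)=\{(\mathsf Tj,j):j\in\mathsf F\}$ for a subspace $\mathsf F\subset\mathbb R^d$ and a linear map $\mathsf T$ with $\|\mathsf T\|\le\Theta^{a_0}$;

(b) if $\mathcal M(\xi',\alpha)=\mathcal M(\xi,\alpha)$ and $\xi'-\xi\in\mathsf F$, then $|\xi'-\xi|\le\Theta^{a_0}\alpha R$.

Choose a basis $\zeta_i=(\ell_i,j_i)$ among the generators. Suppose the $j_i$ were dependent. Cramer's rule would give a nontrivial integer relation $\sum c_ij_i=0$ with $|c_i|\le C\Theta^d$. Then $\ell=\sum c_i\ell_i$ would be nonzero, with $|\ell|\le C\Theta^{d+1}$ and $|\omega\cdot\ell|\le C\Theta^d\alpha$. This contradicts (D1).

So the $j_i$ are independent. They lie in a lattice, so their Gram determinant is bounded below, and their dual basis has size $O(\Theta^{d-1})$. This proves (a).

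For (b) we may assume $\mathsf F\ne0$. The vector $\varpi$ of (D2) depends only on the space $\mathcal M(\xi,\alpha)$. The orthogonal projections $y,y'$ of $\hat\xi,\hat\xi'$ on $\mathsf F$ are within $C\Theta^d\alpha$ of $\varpi$. Since $|y|\le1$, (D2) forces $|y|,|y'|\le1-c\gamma\Theta^{-\tau_0}$.

The points $\xi,\xi'$ have the same component $\xi^\perp$ orthogonal to $\mathsf F$, and
$$\xi=\xi^\perp+|\xi^\perp|\frac{y}{\sqrt{1-|y|^2}},$$
with the same formula for $\xi',y'$. Hence $|\xi-\xi'|\le CR\,\Theta^{3\tau_0/2+d}\alpha$. This proves (b).

*Step 2.* Choose $\eta$ so that $\eta(a_0+(a_0+3)d)=\delta/4$. For $0\le r\le d$ put
$$\alpha_r=\Theta^{(a_0+3)r}\alpha_0,\qquad\lambda_r=\Theta^{-2}\alpha_rR.$$
Then $\Theta^{a_0}\alpha_d\le R^{-\delta/2}$ and $\lambda_r\ge\Theta$. We prove the following claim by induction on $r$.

*If $\dim\mathcal M(\xi,\alpha_r)\le r$, then the component of $\xi$ lies within distance $\lambda_r$ of $\xi$.*

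For $r=0$, all links at $\xi$ have label $0$. Let $r\ge1$, and suppose that a path from $\xi$ first leaves the ball of radius $\lambda_r$ at the point $\xi'$. Every point $\xi''$ of the path up to $\xi'$ is within $2\lambda_r$ of $\xi$. So $|\hat\xi''-\hat\xi|\le8\Theta^{-2}\alpha_r$, and
$$\mathcal M(\xi'',\alpha_{r-1})\subset\mathcal M(\xi,\alpha_r).\tag{3.7}$$
In particular all labels of the path lie in $\mathcal M(\xi,\alpha_r)$, so $\xi'-\xi$ lies in the corresponding space $\mathsf F$.

Since $|\xi'-\xi|>\lambda_{r-1}$, the induction hypothesis shows that $\mathcal M(\xi,\alpha_{r-1})$ and $\mathcal M(\xi',\alpha_{r-1})$ both have dimension at least $r$. By (3.7), both equal $\mathcal M(\xi,\alpha_r)$. Now (b) gives $|\xi'-\xi|\le\lambda_r/\Theta$, a contradiction.

*Step 3.* By (a), the claim applies to $\xi_*$ with $r=d$. Its component stays far from the boundary of the shell, so it is the whole block. By (3.7), all its labels lie in $\mathcal M(\xi_*,\alpha_d)$, and thus satisfy $\ell=\mathsf Tj$ for one map $\mathsf T$.

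Put $k(\xi)=\mathsf T(\xi-\xi_*)$. Summing labels along a path shows that $k$ is integer valued, and (3.5) is clear. The bound $\Theta^{a_0}\lambda_d\le R^{1-\delta/2}$ gives (3.6). ∎

## 4. A Reducibility Theorem under a Velocity Condition

Together with $P$, let symmetric operators $\dot P=(\dot P_1,\dots,\dot P_n)$ in $\mathcal S^\beta$ be given. In the applications $\dot P=\partial_\omega P$. For $\psi\in\mathcal H^1$ with $\langle J\psi,\psi\rangle\ne0$, define the *velocity*
$$\mathbf v(\psi)=\frac{\langle(JD_\theta+\dot P)\psi,\psi\rangle}{\langle J\psi,\psi\rangle}\in\mathbb R^n.$$
Along a smooth branch of eigenfunctions of $K$, this is the gradient of the eigenvalue in $\omega$. Note that
$$\mathbf v(e^{\mathrm i\ell\cdot\theta}\psi)=\mathbf v(\psi)+\ell,\qquad Ke^{\mathrm i\ell\cdot\theta}\psi=e^{\mathrm i\ell\cdot\theta}(K+\omega\cdot\ell)\psi.\tag{4.1}$$
Velocities are measured in the sup-norm. Put $p=2(n+d)+7$ and $\tau=3p$.

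**Definition 4.1.** An *$M$-mode of energy* $E\in\mathbb R$ is a function $\psi$ with
$$\langle J\psi,\psi\rangle=\pm1,\qquad\|\psi\|_p\le M,\qquad\|(K-E)\psi\|_0\le M^{-\tau}.$$
Condition $(V_M)$ requires that

- $|\mathbf v(\psi)-\mathbf v(\psi')|<1/M$ for any two $M$-modes of the same energy;
- $|\mathbf v(\psi)|<1/M$ for any $M$-mode of energy $0$.

Condition $(V_M^+)$ is the stronger one obtained by replacing $M^{-\tau}$ with $2M^{-\tau}$ and $1/M$ with $1/(2M)$.

**Remark 4.1.** Let $M\ge2$ and let $(V_M^+)$ hold for $(P,\dot P)$. Then $(V_M)$ holds for every pair within distance $M^{-\tau-4}$ of $(P,\dot P)$ in the norm $\mathcal H^1\to\mathcal H^0$. Indeed, the errors change by at most $M^{-\tau-3}$ and the velocities by at most $M^{-\tau-2}$.

We make the following assumptions.

- **(A1) Asymptotics of the frequencies:** $h$ satisfies (3.1).
- **(A2) Non-resonance conditions:** $\omega\in\mathcal D_\gamma$.
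- **(A3) Regularity:** $P$ and the $\dot P_i$ are symmetric elements of $\mathcal S^\beta$, with $|P|_{\beta,q},|\dot P_i|_{\beta,q}\le\epsilon_0$.
- **(A4) Velocity condition:** $(V_M)$ holds for all integers $M\ge1/\gamma$.

**Theorem 4.1.** *There are $q=q(n,d,\beta)$, $\kappa=\kappa(n,d)$ and a uniform $\epsilon_0>0$ such that (A1)–(A4) imply the following.*

*(i) There is an admissible $\Psi$ with $\Psi^{-1}K\Psi=\omega\cdot D_\theta+A$, where $A$ is independent of $\theta$, self-adjoint, diagonal and invertible. It differs by a smoothing operator from an operator $A_0$ such that*
$$A_0e_a=\mu_ae_a,\qquad\tfrac12h(\xi)\le\sigma\mu_a\le2h(\xi)\qquad(a=(\xi,\sigma)).\tag{4.2}$$
*If $P$ is diagonal, so is $\Psi$.*

*(ii) $K$ is bijective on smooth functions. For all $s\ge0$, with uniform constants,*
$$\|K^{-1}f\|_s\le C_s\big(\|f\|_{s+\kappa}+\lceil P\rceil_{s+\kappa}\|f\|_\kappa\big).\tag{4.3}$$

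This theorem concerns a single frequency. The measure estimate is independent of it.

**Proposition 4.1.** *Let $\mathcal O\subset[0,2\pi]^n$ be a Borel set. Let $(P,\dot P)$ be a jet on $\mathcal O$ of symmetric operators $\mathcal H^1\to\mathcal H^0$, with norm at most $1$. Then the set where $(V_M^+)$ fails is closed in $\mathcal O$ and has measure at most $CM^{-7}$, where $C=C(n,\Gamma)$.*

Both results are proved in Section 6.

## 5. Applications to some Hamiltonian PDEs

Suppose first that $P$ is $O(\epsilon)$ in $\mathcal S^\beta$ and does not depend on $\omega$, and take $\dot P=0$. By (3.3) and Proposition 4.1, (A2) and (A4) hold outside a set of measure $O(\gamma)$. Let $\gamma\to0$ so slowly, as $\epsilon\to0$, that (A3) holds. Theorem 4.1(i) then gives formula (1.3) for the system (3.2).

For integers $s\ge0$, (4.2) shows that $\|A^sW\|_0$ is equivalent to $\|W\|_s$. By duality and interpolation, $e^{-\mathrm itA}$ is bounded on each $H^s$ uniformly in $t$. The eigenvectors of $A$ are smooth. Their finite combinations are dense in $H^s$ and give quasi-periodic solutions. Thus the conclusion of Corollary 1.1 holds for (3.2).

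To prove Theorem 1.1 and Corollary 1.1, it remains to write (1.1) and (1.2) in the form (3.2).

### 5.1 The derivative wave equations

The functions $W_\pm=D_mu\pm\mathrm iu_t$ satisfy
$$\mathrm i\partial_tW_\pm=\pm\big(D_mW_\pm+\tfrac\epsilon2V(W_++W_-)\big).$$
This is (3.2) with $h(\xi)=\sqrt{|\xi|^2+m}$ and $P=\frac\epsilon2\begin{pmatrix}V&V\\V&V\end{pmatrix}$.

### 5.2 The half-wave equations

Choose $h$ as in (3.1), with $h(\xi)=|\xi|+1$ on $\Gamma^*$, and let $P=\epsilon\operatorname{diag}(V,V)$. Then $u$ solves (1.2) exactly when $e^{\mathrm it}u$ solves the second component of (3.2). Since $\Psi$ and $A$ are diagonal, we can restrict them to that component and absorb the factor $e^{\mathrm it}$ into $A$.

### 5.3 The nonlinear equations

We prove Theorem 1.2. Given (1.4), put $\beta=\beta_1+\beta_2-1$ and $F(\theta,x,w)=2\int_0^{\operatorname{Re}w}f(\theta,x,y)\,dy$. The substitution $u=D_m^{\beta/2-\beta_2}\operatorname{Re}w$ makes (1.5) equivalent to (1.4). It therefore suffices to solve
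$$\mathcal F(w):=\omega\cdot D_\theta w+D_mw+\epsilon D_m^{\beta/2}F_{\bar w}(\theta,x,D_m^{\beta/2}w)=0.$$

The differential $\mathcal L=d\mathcal F(w)$ satisfies $(\mathcal Lg,\overline{\mathcal Lg})=JK(g,\bar g)$, where $h(D_x)=D_m$ and
$$P=P(w)=\epsilon D_m^{\beta/2}\begin{pmatrix}F_{w\bar w}&F_{\bar w\bar w}\\F_{ww}&F_{w\bar w}\end{pmatrix}D_m^{\beta/2}.$$
This operator is symmetric. The equation linearized at a solution is (3.2), with $W=(g,\bar g)$.

*Tame estimates.* Fix $\gamma$. In this subsection functions are jets in $\omega$, norms are jet norms, and $\dot P=dP(w)[\dot w]$. We enlarge $\kappa$ so that it exceeds $\tau$ and all the fixed losses of derivatives below.

Let $w$ be smooth, with $\|w\|_{2\kappa}\le1$. By the Moser product and composition inequalities, (A3) and the hypothesis of Proposition 4.1 hold for small $\epsilon$, and $\lceil P(w)\rceil_s\le C_s(1+\|w\|_{s+2})$. The same inequalities give, for $\|g\|_{2\kappa}\le1$,
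$$\begin{gathered}\|\mathcal F(w)\|_s\le C_s(\epsilon+\|w\|_{s+\kappa}),\qquad\|\mathcal Lg\|_\kappa\le C\|g\|_{2\kappa},\\\|\mathcal F(w+g)-\mathcal F(w)-\mathcal Lg\|_\kappa\le C\|g\|_{2\kappa}^2.\end{gathered}\tag{5.1}$$

On a set of frequencies where (A2) and (A4) hold, we also have
$$\|\mathcal L^{-1}f\|_s\le C_s(\|f\|_{s+\kappa}+\|w\|_{s+\kappa}\|f\|_\kappa).\tag{5.2}$$
For each $\omega$ this is (4.3), since $JK$ commutes with the involution $(g_1,g_2)\mapsto(\bar g_2,\bar g_1)$. To pass to jets, put $g=\mathcal L^{-1}f$ and $\dot g=\mathcal L^{-1}(\dot f-\dot{\mathcal L}g)$. If $\mathsf r$ denotes the first order Taylor remainder from $\omega$ to $\omega'$, then
$$\mathcal L(\omega')\,\mathsf r(g)=\mathsf r(f)-\mathsf r(\mathcal L)g(\omega)-(\mathcal L(\omega')-\mathcal L(\omega))\,\dot g(\omega)\cdot(\omega'-\omega).$$
The resolvent identity treats the increment of $\dot g$ in the same way. Three successive applications of (4.3) give (5.2).

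*The iteration.* Let $T_\nu=T_0^{(3/2)^\nu}$, and let $\Pi_\nu$ be the projection on $\langle z\rangle\le T_\nu$. Put $M_0=1/\gamma$ and $M_\nu=T_\nu$ for $\nu\ge1$. Starting from $w_0=0$ and $\mathcal O_0=\mathcal D_\gamma$, define
$$\mathcal O_{\nu+1}=\{\omega\in\mathcal O_\nu:\ (V_M^+)\text{ holds for }P(w_\nu)\text{ and all integers }M\ge M_\nu\},$$
$$w_{\nu+1}=w_\nu-\Pi_\nu g_\nu,\qquad g_\nu=\mathcal L(w_\nu)^{-1}\mathcal F(w_\nu)\quad\text{on }\mathcal O_{\nu+1}.$$
Write $x_\nu=\|\mathcal F(w_\nu)\|_\kappa$ and $y_\nu(s)=1+\|w_\nu\|_s$. For $T_0$ large, and then $\epsilon$ small, we prove by induction that
$$x_\nu\le T_\nu^{-10\kappa},\qquad y_\nu(26\kappa)\le T_\nu^{6\kappa},\qquad\|w_{i+1}-w_i\|_{2\kappa}\le CT_i^{-8\kappa}\quad(i<\nu).\tag{5.3}$$

First we check (A4) for $P(w_\nu)$ on $\mathcal O_{\nu+1}$. For $M\ge M_\nu$ it holds by definition. If $M_i\le M<M_{i+1}$ with $i<\nu$, then $(V_M^+)$ holds for $P(w_i)$, and $\|w_\nu-w_i\|_{2\kappa}\le CT_{i+1}^{-16\kappa/3}$. So Remark 4.1 gives $(V_M)$.

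Now (5.1) and (5.2) give $\|g_\nu\|_0\le Cx_\nu$ and $\|g_\nu\|_{s-2\kappa}\le C_sy_\nu(s)$. Moreover, $\mathcal F(w_{\nu+1})$ is the sum of $\mathcal L(I-\Pi_\nu)g_\nu$ and a quadratic remainder. Hence, for $s\ge4\kappa$,
$$\|w_{\nu+1}-w_\nu\|_{2\kappa}\le CT_\nu^{2\kappa}x_\nu,\qquad y_{\nu+1}(s)\le C_sT_\nu^{2\kappa}y_\nu(s),$$
$$x_{\nu+1}\le C_sT_\nu^{4\kappa-s}y_\nu(s)+CT_\nu^{4\kappa}x_\nu^2.$$
For $s=26\kappa$ we get $y_{\nu+1}\le CT_\nu^{8\kappa}$ and $x_{\nu+1}\le CT_\nu^{-16\kappa}$. This closes the induction.

For every $s$, the recursion for $y_\nu$ gives $y_\nu(s)=O(T_\nu^{6\kappa})$. Interpolating with (5.3), we obtain $\|w_{\nu+1}-w_\nu\|_{s/3}=O(T_\nu^{-7\kappa/3})$. Thus on $\bigcap_\nu\mathcal O_\nu$ the sequence converges in $C^\infty$ to a solution $w$, and $\|w\|_{2\kappa}\le CT_0^{-8\kappa}$.

The verification of (A4) applies also to $P(w)$. So Theorem 4.1(i) gives the linear stability.

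By Proposition 4.1, the excluded frequencies have measure at most $C\gamma+C\sum_\nu M_\nu^{-6}$. Letting $\gamma\to0$ and $T_0\to\infty$ slowly as $\epsilon\to0$ completes the proof of Theorem 1.2. ∎

## 6. Proof of the reducibility Theorem 4.1

### 6.1 Basic strategy

We first make the resonant normal form autonomous. Each of its Floquet eigenfunctions can still be multiplied by $e^{\mathrm ik\cdot\theta}$, and we use this freedom to place all velocities in one open unit cube. By (4.1) and (A4), no resonance with $\ell\ne0$ is then possible. Terms with $\ell=0$ between modes of the same sign go into the normal form, so nearly equal eigenvalues cause no small divisors.

We fix
$$\tau_1=(p+1)\tau+2,\qquad b=\tau_1+d,\qquad N=30b.$$
Constants $c,C$ in this section are uniform.

**Lemma 6.1.** *Assume (A1)–(A3), with $q$ large and $\epsilon_0$ small. There is an admissible $\Psi_0$, with uniform bounds, such that*
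$$\Psi_0^{-1}K\Psi_0=\omega\cdot D_\theta+A_0+Q_0.$$
*Here $A_0$ satisfies (4.2), $Q_0$ is smoothing, and $[Q_0]_N\le C\epsilon_0$. Moreover, there is a cube $\mathcal C=y+(-\frac12,\frac12)^n$, with $|y|\le\frac14$, such that*
$$\operatorname{dist}(\mathbf v(\Psi_0e_a),\mathbb R^n\setminus\mathcal C)\ge c\langle\xi\rangle^{-d-1}\quad\text{for all }a=(\xi,\sigma).\tag{6.1}$$

*Proof.* Apply Propositions 3.1 and 3.2. Let $\mathcal B$ be a block of sign $\sigma$. By (3.5), the finite-dimensional space spanned by
$$e^{\mathrm ik(\xi)\cdot\theta}e_{(\xi,\sigma)},\qquad\xi\in\mathcal B,$$
is invariant under the symmetric operator $K_0+Z$. Choose an orthonormal eigenbasis $\phi_a$, indexed by $a\in\mathcal B\times\{\sigma\}$, with eigenvalues $\mu_a'$.

Let $\vartheta=R_0^{-\delta/2}+C(R_0)\epsilon_0$. By (3.6) and the estimates of Proposition 3.1,
$$\mu_a'=\langle(K_0+Z)\phi_a,\phi_a\rangle=\sigma h(\xi)+O(\vartheta\langle\xi\rangle),\qquad v_a:=\mathbf v(U\phi_a)=O(\vartheta\langle\xi\rangle).$$

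The sum $\sum_a\langle\xi\rangle^{-d-1}$ is finite. So, for small $c$, we can choose $y\in[-\frac14,\frac14]^n$ such that every coordinate of every $v_a-y$ is at distance at least $c\langle\xi\rangle^{-d-1}$ from $\frac12+\mathbb Z$. Let $k_a\in\mathbb Z^n$ satisfy $v_a+k_a\in\mathcal C$. Since $k_a=0$ when $|v_a|<1/4$, we always have $|k_a|\le4|v_a|$.

Define
$$U_1(\theta)e_a=e^{\mathrm ik_a\cdot\theta}\phi_a(\theta,\cdot),\qquad\mu_a=\mu_a'+\omega\cdot k_a.$$
Fix $R_0$ large and then $\epsilon_0$ small, so that $\vartheta$ is small. Then (4.2) holds.

On each block, $U_1(\theta)$ is a constant unitary matrix with its rows and columns multiplied by phases, so it is unitary. It moves an index $(k,\xi)$ by at most $\langle\xi\rangle/2$. A dyadic decomposition therefore shows that it is admissible, with uniform bounds.

We have $(K_0+Z)U_1=U_1(\omega\cdot D_\theta+A_0)$. Take $\Psi_0=UU_1$. Then (6.1) follows from (4.1), and Lemma 2.1(i) estimates $Q_0$, provided that Proposition 3.1 was applied with a large enough index. ∎

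### 6.2 Solving the homological equation

Let $L_0\ge1/\gamma$ be a large integer and $L_\nu=2^\nu L_0$. Let $\pi_\nu$ be the projection on $\langle\xi\rangle\le L_\nu$. Take $\epsilon_0$ so small that $[Q_0]_N\le L_0^{-N}$. The constants in the induction do not depend on $L_0$.

Suppose that
$$\Psi_\nu^{-1}K\Psi_\nu=\omega\cdot D_\theta+A_\nu+Q_\nu,$$
with the following properties.

- **(H1)** $\Psi_\nu$ is admissible, and its norms on $\mathcal H^0$ and $\mathcal H^p$ are at most twice those of $\Psi_0$.
- **(H2)** $B_\nu=A_\nu-A_0$ is independent of $\theta$, symmetric and diagonal. Moreover $B_\nu=\pi_\nu B_\nu\pi_\nu$ and $[B_\nu]_{\tau_1}\le L_0^{-\tau_1}$.
- **(H3)** $Q_\nu$ is smoothing, $[Q_\nu]_0\le L_\nu^{3-N}$ and $[Q_\nu]_N\le L_\nu^2$.

Note that (4.2) and (H2) give $JA_\nu\ge c>0$.

**Lemma 6.2.** *Let $\mu,\mu'$ be eigenvalues of $A_\nu$ on the range of $\pi_\nu$, and let $0<|\ell|\le L_\nu$. Then*
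$$|\omega\cdot\ell+\mu-\mu'|\ge L_\nu^{-\tau_1},\qquad|\omega\cdot\ell+\mu|\ge L_\nu^{-\tau_1}.$$

*Proof.* Let $\phi$ be a unit eigenvector for $\mu$ with $J\phi=\pm\phi$. We first show that
$$\operatorname{dist}(\mathbf v(\Psi_\nu\phi),\mathbb R^n\setminus\mathcal C)\ge cL_\nu^{-d-1}.\tag{6.2}$$

The identity $\mu\phi=A_0\phi+B_\nu\phi$ gives, for $0\le s\le\tau_1$,
$$\|\phi\|_{s+1}\le C|\mu|\,\|\phi\|_s,\qquad|\mu|\,\|\phi\|_{-s-1}\le C\|\phi\|_{-s}.$$
Let $R$ be the least integer with $R\ge L_0+|\mu|$. Then $R\le CL_\nu$, and
$$\|\phi\|_p\le CR^p,\qquad\|(A_0-\mu)\phi\|_0=\|B_\nu\phi\|_0\le C(L_0|\mu|)^{-\tau_1}\le CR^{-\tau_1}.$$
Hence $|\mu_a-\mu|\le CR^{-\tau_1}$ for some $a=(\xi,\sigma)$, and $\langle\xi\rangle$ is comparable to $|\mu|$. We also have
$$\|Q_0e_a\|_0\le(L_0\langle\xi\rangle)^{-N},\qquad\|Q_\nu\phi\|_0\le L_\nu^{3-N}.$$

It follows that $\Psi_0e_a$ and $\Psi_\nu\phi$ are both $M$-modes of energy $\mu$, with $M=R^{p+1}$. By (A4), their velocities differ by less than $R^{-p-1}$. Together with (6.1), this proves (6.2).

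Now let $\phi'$ be a similar eigenvector for $\mu'$, and let $M=L_\nu^{p+1}$. If the first inequality of the lemma fails, then $e^{\mathrm i\ell\cdot\theta}\Psi_\nu\phi$ and $\Psi_\nu\phi'$ are $M$-modes of energy $\mu'$. The velocity of the former lies in $\ell+\mathcal C$, which is disjoint from $\mathcal C$. By (6.2) for $\phi'$, the two velocities differ by at least $cL_\nu^{-d-1}>1/M$. This contradicts (A4).

If the second inequality fails, then $e^{\mathrm i\ell\cdot\theta}\Psi_\nu\phi$ is an $M$-mode of energy $0$ whose velocity has size at least $1/4$. This again contradicts (A4). ∎

We drop the index $\nu$. Let $\bar Q=\sum_{|\ell|\le L}\pi\hat Q(\ell)\pi\,e^{\mathrm i\ell\cdot\theta}$, and let $\hat A$ be the part of $\pi\hat Q(0)\pi$ that commutes with $J$. Since $Q$ is $J$-symmetric, $\hat A$ is symmetric. The homological equation is
$$[\omega\cdot D_\theta+A,Y]+\bar Q=\hat A.\tag{6.3}$$

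We solve it in a common orthonormal eigenbasis of $A$ and $J$ on the range of $\pi$, by dividing the entries of $\hat A-\bar Q$ by $\omega\cdot\ell+\mu-\mu'$. For $\ell\ne0$ we use Lemma 6.2. For $\ell=0$ only entries between opposite signs occur, and there $|\mu-\mu'|\ge c$.

The solution $Y$ is $J$-skew. The range of $\pi$ has dimension $O(L^d)$, so comparison with the Hilbert–Schmidt norm gives
$$[Y]_s\le C_sL^{s+b}[Q]_0,\qquad[\hat A]_s\le CL^s[Q]_0.\tag{6.4}$$

### 6.3 KAM iteration and convergence

Put $\Psi_{\nu+1}=\Psi_\nu e^Y$ and $A_{\nu+1}=A_\nu+\hat A$. By (6.3),
$$Q_{\nu+1}=(Q-\bar Q)+(e^{-Y}Qe^Y-Q)+\int_0^1\big(e^{-tY}(\hat A-\bar Q)e^{tY}-(\hat A-\bar Q)\big)\,dt.$$
We have $[Q-\bar Q]_s\le2[Q]_s$ and $[Q-\bar Q]_0\le3L^{-s}[Q]_s$. Write $x_\nu=[Q_\nu]_0$ and $y_\nu=[Q_\nu]_s$. By (2.2) and (6.4), for every $s\ge0$,
$$\begin{aligned}x_{\nu+1}&\le3L_\nu^{-s}y_\nu+CL_\nu^bx_\nu^2,\\y_{\nu+1}&\le(2+C_sL_\nu^bx_\nu)\,y_\nu+C_sL_\nu^{s+b}x_\nu^2.\end{aligned}\tag{6.5}$$

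For $s=N$ and $L_0$ large, these give $x_{\nu+1}\le4L_\nu^{2-N}\le L_{\nu+1}^{3-N}$ and $y_{\nu+1}\le4L_\nu^2$. This is (H3) at step $\nu+1$. Properties (H1) and (H2) follow by summing (6.4) over the steps. We now fix $L_0$ and $\epsilon_0$.

The decay improves by itself. Suppose that $x_\nu=O(L_\nu^{-t})$ for some $t\ge N-3$, and take $s=2t-b$ in (6.5). For large $\nu$ we get $y_{\nu+1}\le3y_\nu+O(1)$. Hence $y_\nu=O(L_\nu^2)$, and
$$x_\nu=O(L_\nu^{b+2-2t})=O(L_\nu^{-t-1}).$$
So $x_\nu$ decays faster than every power of $L_\nu$.

By (6.4), the iteration converges in every norm $[\cdot]_s$. Its limits have the form
$$\Psi=\Psi_0(I+S_+),\qquad\Psi^{-1}=(I+S_-)\Psi_0^{-1},\qquad A=A_0+B,$$
with $S_\pm$ and $B$ smoothing. Moreover, (H3) and (6.4) give the uniform bound
$$[S_\pm]_{28b}+[B]_{28b}\le C.\tag{6.6}$$
If $P$ is diagonal, every transformation that we used is diagonal. This proves Theorem 4.1(i).

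### 6.4 The tame estimate

Let $G=(\omega\cdot D_\theta+A)^{-1}$, with blocks $G_k=(\omega\cdot k+A)^{-1}$. For $k\ne0$, take the least $\nu$ with $L_\nu\ge C_1|k|$, where $C_1$ is large. By Lemma 6.2 and (4.2), the spectrum of $A_\nu$ is at distance at least $L_\nu^{-\tau_1}$ from $-\omega\cdot k$. Also $\|A-A_\nu\|\le CL_\nu^{3-N}$. Using $JA\ge c$ for $k=0$, we conclude that
$$\|G_k\|\le C\langle k\rangle^{\tau_1}\quad\text{for all }k.$$

With $\lambda=\omega\cdot k+\mu_a$, we have $e_a=\lambda G_ke_a+G_kBe_a$. For $a'\ne a$ this gives
$$1\le\|G_k\|(|\lambda|+\|Be_a\|_0),\qquad|\lambda|\,|\langle G_ke_a,e_{a'}\rangle|\le\|G_k\|\,\|Be_a\|_0.$$
Therefore $|\langle G_ke_a,e_{a'}\rangle|\le2\|G_k\|^2\|Be_a\|_0$, and by symmetry the same holds with $Be_{a'}$ on the right. Since $B$ is smoothing, $G$ preserves smooth functions. Hence $K$ is bijective on them, and
$$K^{-1}=\Psi_0(I+S_+)G(I+S_-)\Psi_0^{-1}.\tag{6.7}$$

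It remains to remove the dependence on the high norms of $S_\pm$ and $B$. Put $\langle z,z'\rangle_+=\max(\langle z\rangle,\langle z'\rangle)$. By (6.6) and (A3), the matrix entries of each of $S_+,S_-,G,K$ are bounded by
$$C\langle z,z'\rangle_+^{2b}\langle z-z'\rangle^{-28b}.$$
Split each of these operators as $X=X^\flat+X^\sharp$, where $X^\flat$ keeps the entries with $\frac12\le\langle z\rangle/\langle z'\rangle\le2$. On the other entries, $|z-z'|\ge\frac12\langle z,z'\rangle_+$. Schur's test gives, with uniform bounds,
$$X^\flat:\mathcal H^{s+2b}\to\mathcal H^s\quad\text{for every real }s,\qquad X^\sharp:\mathcal H^{-12b}\to\mathcal H^{12b}.$$
In particular $\|K^{-1}f\|_0\le C\|f\|_{6b}$.

Let $\mathcal T$ be the right side of (6.7) with $S_\pm,G$ replaced by $S_\pm^\flat,G^\flat$, and put $\mathcal E=\mathcal TK^\flat-I$. The bounds for $\Psi_0$ are uniform for every $s$. Hence
$$\mathcal T:\mathcal H^{s+6b}\to\mathcal H^s,\qquad\mathcal E:\mathcal H^{s+8b}\to\mathcal H^s$$
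for every $s$, with uniform bounds.

Expanding $K^{-1}K=I$ expresses $\mathcal E$ as a sum of products, each containing a factor $X^\sharp$. Thus $\mathcal E:\mathcal H^0\to\mathcal H^2$. We interpolate this with the bound $\mathcal H^{s+8b}\to\mathcal H^s$, giving the latter the weight $1/(8b+2)$. Since $s$ is arbitrary, we obtain $\mathcal E:\mathcal H^{s-1}\to\mathcal H^s$ for every $s$.

Finally, let $Ku=f$, so that $u=\mathcal Tf-\mathcal TK^\sharp u-\mathcal Eu$. Since $K^\sharp=JP^\sharp$, we have $\|K^\sharp u\|_s\le C_s\lceil P\rceil_{s+b}\|u\|_0$. Consequently
$$\|u\|_s\le C_s\big(\|f\|_{s+6b}+\lceil P\rceil_{s+7b}\|u\|_0+\|u\|_{s-1}\big).$$
We absorb the last term by interpolation and use $\|u\|_0\le C\|f\|_{6b}$. This proves (4.3) with $\kappa=7b$. ∎

### 6.5 Measure estimate

We prove Proposition 4.1. Modes are understood in the sense of $(V_M^+)$. Their energies are bounded, and the ball $\|\psi\|_p\le M$ is compact in $\mathcal H^1$. So the set where $(V_M^+)$ fails is closed in $\mathcal O$.

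We may assume that $M$ is large. Fix a coordinate $i$ and a segment of length $r=M^{-p}$ parallel to the $i$-th axis. Let $\omega^1,\dots,\omega^l$ be points of $\mathcal O$ on this segment, whose $i$-th coordinates $t_\alpha$ are at mutual distance at least $r^2$. Suppose that at each $\omega^\alpha$ there are modes $\psi_\alpha,\psi_\alpha'$ of energy $E_\alpha$ with
$$|\mathbf v_i(\psi_\alpha)-\mathbf v_i(\psi_\alpha')|\ge1/(2M).$$
We shall bound $l$.

Let $\mathcal V=JD_{\theta_i}+\dot P_i(\omega^1)$. In the norm $\mathcal H^1\to\mathcal H^0$,
$$JK(\omega^\alpha)-JK(\omega^{\alpha'})=(t_\alpha-t_{\alpha'})(\mathcal V+O(r)).$$
Since $JK$ is symmetric, for $\alpha\ne\alpha'$ we obtain
$$\langle\mathcal V\psi_\alpha,\psi_{\alpha'}\rangle=\frac{E_\alpha-E_{\alpha'}}{t_\alpha-t_{\alpha'}}\langle J\psi_\alpha,\psi_{\alpha'}\rangle+O(M^2r+M^{1-\tau}r^{-2}).$$
The error is $O(M^{2-p})$. The same formula holds for the modes $\psi'$, with the same quotient. This quotient therefore cancels in
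$$g_{\alpha\alpha'}=\langle\mathcal V\psi_\alpha,\psi_{\alpha'}\rangle\langle J\psi_\alpha',\psi_{\alpha'}'\rangle-\langle J\psi_\alpha,\psi_{\alpha'}\rangle\langle\mathcal V\psi_\alpha',\psi_{\alpha'}'\rangle.$$
Hence $g_{\alpha\alpha'}=O(M^{4-p})$ for $\alpha\ne\alpha'$, whereas $|g_{\alpha\alpha}|\ge1/(3M)$.

Replace all modes by their projections on $\langle z\rangle\le M$. This changes each entry by $O(M^{5-p})$. The new matrix is the Gram matrix of the vectors $\psi_\alpha\otimes\psi_\alpha'$ for a fixed sesquilinear form on a space of dimension $l_0\le CM^{2(n+d)}$. So its rank is at most $l_0$.

On the other hand, $l_0M^{5-p}=O(M^{-2})$. Any principal submatrix of size $l_0+1$ would thus be strictly diagonally dominant, hence invertible. Therefore $l\le l_0$.

The frequencies on the segment at which the first part of $(V_M^+)$ fails in the coordinate $i$ are thus covered by $l_0$ intervals of length $2r^2$. They occupy a proportion at most $2l_0r\le CM^{-7}$ of the segment.

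For the second part of $(V_M^+)$, all $E_\alpha$ vanish, and the same argument applies to $g_{\alpha\alpha'}=\langle\mathcal V\psi_\alpha,\psi_{\alpha'}\rangle$. Fubini's theorem and summation over $i$ finish the proof. ∎

## 7. Appendix: Proof of Theorem 1.3

We find rays along which the frequency $|\xi|$ grows by an arbitrarily large factor. The mechanism is that of Arnold's example [A]; see [DLS] for its use in forced geodesic flows.

### 7.1 Growth along rays

Fix a small $\epsilon_1>0$. Let $g\ge0$ be a nonzero smooth function on the circle, supported in $|x_1-\pi|<r$. Put
$$c_0(x_1)=1-\epsilon_1(1-\cos x_1),\qquad c=c_0(x_1)+\epsilon_2g(x_1)(\cos\theta_1+\cos x_2).$$
Consider the Hamiltonian $\mathsf H=c|\xi|$, with $\dot\theta_1=\omega_1$, on the invariant set $\xi_3=\dots=\xi_d=0$. Along its orbits,
$$\dot{\mathsf H}=-\epsilon_2g|\xi|\,\omega_1\sin\theta_1,\qquad\frac d{dt}(\mathsf H-\xi_2)=-\epsilon_2g|\xi|\,(\omega_1\sin\theta_1+\sin x_2).\tag{7.1}$$

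Let $\Sigma$ be the section $\{x_1=\pi-r,\ \xi_1>0,\ \xi_2>0\}$, modulo dilations of $\xi$. It has coordinates $(\theta_1,x_2,e)$, where $e=\mathsf H/\xi_2-1$. Let $\Sigma_0$ be the torus $\{e=0\}$.

Choose $r$ small, and then $\epsilon_2>0$ small, independently of $\omega_1\in[0,2\pi]$. Then every orbit from $\Sigma_0$ crosses the strip $|x_1-\pi|\le r$ transversally, with $\xi_2>0$, in time less than $10^{-3}$. The function $c-1$ can be made arbitrarily small in $C^\infty$.

Consider the points $z_y=(-\frac1{10},y,0)\in\Sigma_0$, for $|y|\le\pi/2$. During their crossing, $-0.7<\omega_1\sin\theta_1<0$. By (7.1) and compactness, $\log\mathsf H$ increases by at least some $\varkappa>0$.

Also by (7.1), the exit value $e(y)$ is positive at $y=-\pi/2$ and negative at $y=\pi/2$. Let $y_*$ be its first zero.

Outside the strip, $\mathsf H$ and $\xi_2$ are constant, and
$$\dot x_1=c_0\sqrt{1-c_0^2/(1+e)^2},\qquad\dot x_2=c_0^2/(1+e).$$
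An orbit leaving the strip with $e>0$ returns to $\Sigma$ after a time $t(e)$, during which $x_2$ advances by some $X(e)$. As $e\downarrow0$, $t(e)\to\infty$, because $1-c_0$ vanishes quadratically at $x_1=0$. The difference $t(e)-X(e)$ has a finite limit by dominated convergence, since $0\le(1-\dot x_2)/\dot x_1\le1/c_0$.

Let $\mathcal P$ be the return map to $\Sigma$. As $y\uparrow y_*$, the angular coordinates of $\mathcal Pz_y$ are
$$\text{const}+t(e(y))\,(\omega_1,1)+o(1),$$
and $t(e(y))$ takes all large values. Since $\omega_1$ is irrational, the points $\mathcal Pz_y$ accumulate at every point of $\Sigma_0$.

For $z\in\Sigma$, let $\varphi(z)=\sup_{t\le0}\log(\mathsf H(0)/\mathsf H(t))\ge0$, computed along the orbit through $z$. Suppose that $\varphi$ is bounded, and let $\varphi^*$ be its upper semicontinuous envelope. We have
$$\varphi(\mathcal Pz)\ge\varphi(z)+\log\big(\mathsf H(\mathcal Pz)/\mathsf H(z)\big),$$
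where the ratio is taken along the orbit. For $y<y_*$, the map $\mathcal P$ and this ratio are continuous near $z_y$. Hence
$$\varphi^*(\mathcal Pz_y)\ge\varphi^*(z_y)+\varkappa.$$
Passing to accumulation points gives $\inf_{\Sigma_0}\varphi^*\ge\inf_{\Sigma_0}\varphi^*+\varkappa$, which is impossible. So $\varphi$ is unbounded.

Any orbit segment can be extended backwards, by at most one period, so that it starts at $\theta_1=0$. This changes $|\xi|$ by a bounded factor. Therefore
$$\sup\{|\xi(t)|/|\xi(0)|:\ t\ge0,\ \theta_1(0)=0\}=\infty.\tag{7.2}$$

### 7.2 Growth of Sobolev norms

We use Egorov's theorem [T, Chapter 7, §8] in the following form. Let $\mathcal U(t)$ be the propagator of $\mathrm i\partial_tw=B(t)w$, where $B(t)$ is a smooth family of symmetric classical scalar pseudodifferential operators of order one. Then $\mathcal U(t)^{-1}\Lambda^s\mathcal U(t)$ is pseudodifferential, with principal symbol $|\xi(t)|^s$ evaluated along the Hamiltonian flow of the principal symbol of $B$.

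Consequently, the norm of $\mathcal U(t)$ on $H^s$ modulo compact operators is at least $\sup(|\xi(t)|/|\xi(0)|)^s$.

For (1.2), take $a=c-1$. The principal symbol is $-\mathsf H$, whose flow is conjugate to that of $\mathsf H$ by $\xi\mapsto-\xi$.

For (1.1), take $a=c^2-1$ and put $w_\pm=c^{1/2}D_mu\pm\mathrm ic^{-1/2}u_t$. Then $\mathrm i\partial_tw_\pm=\pm cD_mw_\pm$, up to terms of order $0$. The quantity $\|w_+\|_0^2-\|w_-\|_0^2=\langle JW,W\rangle$ is conserved, so the diagonal entries of this system are symmetric. Adding to $(w_+,w_-)$ a correction of order $-1$ removes the off-diagonal entries up to order $-1$. By Duhamel's formula, the propagator differs from that of the diagonal part by a compact operator.

In both cases, (7.2) shows that the propagators are not uniformly bounded on $H^s$ for $s>0$. The uniform boundedness principle gives an unbounded solution. ∎
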